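\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\def\pf{\noindent{\it Proof: }}
\def\e#1{(\ref{#1})}
\def\p{\partial}\def\la{\lambda}\def\ze{\zeta}\def\vp{\varpi}\def\Si{\Sigma}
\def\A{\mathcal A}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cD{\mathcal D}
\def\G{\mathcal G}\def\I{\mathcal I}\def\J{\mathcal J}
\def\C{\mathbb C}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\sC{\mathsf C}\def\sZ{\mathsf Z}\def\sS{\mathsf S}
\def\Mb{\overline{\mathcal M}}\def\ti{\widetilde}\def\wh{\widehat}

\begin{document}
\title{Resurgence of the genus expansion of the quintic threefold\\ near the conifold point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large genus behavior of the Gromov-Witten potentials of a quintic
threefold near the conifold point. In a disc of fixed radius, the Borel transform of the
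partition function continues analytically with singularities only at the integer multiples
of the vanishing period. The Stokes jump is given by the same partition function,
evaluated after a modular transformation of the string coupling. This yields a complete
asymptotic expansion of $F_g$ as $g\to\infty$, and proves the part of the resurgence
conjecture for the quintic which concerns the conifold singularity.
\end{abstract}

\section{Introduction}

Mirror symmetry describes the Gromov-Witten invariants of a quintic threefold $X_5$ by
means of one hypergeometric series. The genus zero prediction goes back to~\cite{CaDGP}
and the higher genus one to~\cite{BCOV}. Genus one was settled in~\cite{Z}, using the
identities of~\cite{ZZ}. The polynomial structure of~\cite{YY} and the Feynman rule
of~\cite{BCOV} were proved in all genera in~\cite{CGL1,CGL2} (see also~\cite{GJR}). The
conifold gap of~\cite{HKQ} has recently been proved in~\cite{CGYZ}, following the case of
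local $\P^2$ in~\cite{Br}.

Each of these results describes the potential $F_g$ for a fixed~$g$. String theory is
concerned with the sum over all~$g$, which diverges. This sum is conjectured to be
resurgent, with Borel singularities at periods of the mirror family and with explicit
Stokes jumps \cite{CESV,GM,GKKM,IM}. For the quintic the conjecture was tested
numerically in~\cite{GKKM}. Theorems~\ref{asym_thm} and~\ref{res_thm} below prove it near
the conifold point, for all singularities in a disc of fixed radius.

Let $D=q\,d/dq$. We define $I_0$ and $T$ from the series of~\cite{ZZ} with $n=5$ by
$$q^w\sum_{d=0}^\infty q^d\,\frac{\prod_{r=1}^{5d}(5w+r)}{\prod_{r=1}^d((w+r)^5-w^5)}
=I_0\,\bigl(1+Tw+O(w^2)\bigr),$$
and put $I_1=DT$. The coefficients of $1,w,w^2,w^3$ span the kernel of
$D^4-5q\prod_{j=1}^4(5D+j)$, whose elements we call {\it periods}. This operator is
singular at the conifold point $q_c=5^{-5}$. With $N_{g,d}$ the Gromov-Witten invariants
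of~$X_5$, let
\begin{gather*}
F_0=\frac56T^3+\frac{25\pi^2}{3}T+100\,\ze(3)+\sum_{d\ge1}N_{0,d}e^{dT},\qquad
F_1=-\frac{25}{12}T+\sum_{d\ge1}N_{1,d}e^{dT},\\
F_g=\sum_{d\ge0}N_{g,d}e^{dT}\quad(g\ge2),\qquad\qquad
\A=\frac{2F_0-TF_0'}{2\pi}\,.
\end{gather*}
Primes denote derivatives in~$T$. These series converge for small~$q$. We continue them
along the interval $(0,q_c)$ to the slit disc
$$\cD_r=\{|q-q_c|<r\}\setminus[q_c,\infty).$$
By~\cite{CaDGP},
\begin{equation}\label{vanishing}
I_0\A=2\pi\sqrt5\,\vp_1\,,\qquad \vp_1=(1-5^5q)+O\bigl((q-q_c)^2\bigr),
\end{equation}
where $\vp_1$ is the vanishing period at~$q_c$. As $q\to q_c$, the function $I_0$ has a
positive limit and $I_1$ grows logarithmically, so neither vanishes on $\cD_r$ for
small~$r$.

For $s\in\C$ and $c=1-s\la/2\pi$, we set
\begin{equation}\label{Zs}
Z_s=c^{28/3}\exp\biggl(\sum_{g\ge0}\Bigl(\frac\la c\Bigr)^{2g-2}F_g\Bigl(\frac Tc\Bigr)
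-\frac{F_0(T)}{\la^2}-F_1(T)\biggr),
\end{equation}
with each $F_g$ expanded at~$T$. Here $28/3=1-\chi(X_5)/24$. Thus
$Z:=Z_0=\exp\sum_{g\ge2}F_g\la^{2g-2}$ is the partition function, and $Z_s$ is
$e^{-s\A/\la}$ times a power series in~$\la$. Define $\phi_0,\phi_1,\ldots$ by
\begin{equation}\label{phi}
(1-\p_s)\,\frac{Z_s}{Z}\,\bigg|_{s=1}=e^{-\A/\la}\sum_{k\ge0}\phi_k\,\la^{k-1}\,.
\end{equation}
Our first result expresses the potentials of large genus through those of small genus.

\begin{thm}\label{asym_thm}
There is $r>0$ such that, for every $q\in\cD_r$ and every $K\ge0$,
$$F_g=\frac1{2\pi^2}\sum_{k=0}^{K-1}\phi_k\,\frac{\Gamma(2g-1-k)}{\A^{2g-1-k}}
+O\biggl(\frac{\Gamma(2g-1-K)}{|\A|^{2g}}\biggr)\qquad(g\to\infty).$$
\end{thm}

For example, with $\beta=(2F_0-2TF_0'+T^2F_0'')/4\pi^2$, we find
$$\phi_0=\A\,e^{\beta/2},\qquad
\phi_1=\biggl(1-\beta+\frac{\A\,T^3F_0'''}{48\pi^3}
+\frac{\A}{2\pi}\Bigl(TF_1'-\frac{28}3\Bigr)\biggr)e^{\beta/2}.$$
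In particular $F_g\sim(2g-2)!\,\A^{2-2g}e^{\beta/2}/2\pi^2$.

Theorem~\ref{asym_thm} reflects only the two nearest Borel singularities. To describe the
others, we define the Borel transform and the truncated Borel sum of
$V=\sum v_k\la^k$ by
$$\wh V(\ze)=\sum_{k\ge1}\frac{v_k\,\ze^{k-1}}{(k-1)!}\,,\qquad
\cS_{\ze_0}V=v_0+\int_0^{\ze_0}e^{-\ze/\la}\,\wh V(\ze)\,d\ze\,.$$
The integral is along a segment. When we apply $\cS_{\ze_0}$, factors $e^{-s\A/\la}$ and
negative powers of $\la$ are left outside. Define polynomials $p_\ell$ by
\begin{equation}\label{pl}
\exp\biggl(\frac i{2\pi}\sum_{k\ge1}\Bigl(\frac1{k^2}+\frac uk\Bigr)x^k\biggr)
=\sum_{\ell\ge0}p_\ell(u)\,x^\ell\,.
\end{equation}

\begin{thm}\label{res_thm}
There are $r,\rho>0$ such that $0<|\A|<\rho$ on $\cD_r$ and the following hold for every
$q\in\cD_r$.\\
$($i$)$ For every $s$, the Borel transform of $e^{s\A/\la}Z_s$ converges near $0$ and
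continues along every path in the disc $|\ze|\le\rho$ which avoids $\A\Z$ after
leaving~$0$. The Borel transform of $\log Z$ is holomorphic on this disc slit along
$\pm\A\,[1,\infty)$.\\
$($ii$)$ Let $0<\theta<\pi/2$ and $\rho'<\rho\cos\theta$, and let $\cS_\pm$ be the Borel
sums with endpoints $\ze_\pm=\rho\,e^{\pm i\theta}\A/|\A|$. As $\la\to0$ with $\A/\la>0$,
\begin{equation}\label{stokes}
\cS_+Z=\sum_{0\le\ell<\rho/|\A|}\cS_-\Bigl(p_\ell(-\p_s)Z_s\big|_{s=\ell}\Bigr)
+O\bigl(e^{-\rho'/|\la|}\bigr).
\end{equation}
\end{thm}

Since $\rho$ is independent of $q$, while $\A\to0$ as $q\to q_c$, every term of the
multi-instanton series occurs in~\e{stokes} once $q$ is close enough to~$q_c$. The formulas
themselves were predicted by physicists. The expansion in Theorem~\ref{asym_thm} is the
one-instanton formula of~\cite{GM,GKKM}, and \e{stokes} is the Stokes automorphism
of~\cite{IM} with Stokes constant~$1$. The model case of the bare conifold is
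in~\cite{PS}.

The proofs use the polynomial structure, the Feynman rule and the gap, which are recalled
in Subsection~\ref{prelim}. The gap controls the polar part of each~$F_g$ but gives no
bound on the regular part. To obtain one, we need the following estimate.

\begin{thm}\label{bound_thm}
There is a constant $C$ such that $|N_{g,d}|\le C^{g+d}\,(2g)!$ for all $g\ge2$ and
$d\ge0$.
\end{thm}

Growth of order $(2g)!$ was anticipated in~\cite{Sh}. For targets with a torus action,
estimates on Gromov-Witten invariants can be obtained by localization~\cite{Ir}. The
quintic has no such action, and we argue by positivity instead.
Section~\ref{further} discusses the modular form of~\e{stokes} and what remains open.

\section{Proofs}

\subsection{Preliminaries}\label{prelim}

The space of periods carries a monodromy invariant symplectic form. A {\it frame} is an
ordered basis $\Pi=(\vp,\vp^*)$ of a Lagrangian plane. We put $Y=(1-5^5q)^{-1}$, $X=1-Y$ and
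$$T_\Pi=\vp^*/\vp,\qquad J=DT_\Pi,\qquad A=DJ/J,\qquad B_k=D^k\vp/\vp,\qquad B=B_1.$$
The frame is {\it regular} where $\vp J\ne0$. Objects without a superscript refer to the
Gromov-Witten frame $(I_0,I_0T)$, for which $J=I_1$.

By~\cite{CGL1}, for $2g-2+m>0$ the function
$$P_{g,m}=(5Y)^{g-1}I_1^m\,I_0^{2-2g}\,F_g^{(m)}$$
is a polynomial in $A,B,B_2,B_3,X$. The mirror theorem gives $P_{0,3}=1$. Substituting the
generators of a frame $\Pi$ gives functions $P^\Pi_{g,m}$.

The monodromy group is Zariski dense in $Sp_4(\C)$ by~\cite{BH}, and $Sp_4(\C)$ acts
transitively on frames. Hence any polynomial identity among the generators and their
derivatives which holds in one frame holds in all of them. This applies to the relation
\begin{equation}\label{YYrel}
D^2J/J=2B^2-2AB-4B_2-X\bigl(A+2B+\tfrac25\bigr)
\end{equation}
of~\cite{YY,ZZ}, and to $P_{g,m+1}=(D+(g-1)(X+2B)-mA)P_{g,m}$. The latter shows that
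$$P^\Pi_{g,m}=(5Y)^{g-1}J^m\vp^{2-2g}\,d^mF^\Pi_g/dT_\Pi^m$$
for locally defined functions $F_g^\Pi$, which are unique for $g\ge2$.

With formal variables $\hbar,x,y$, we set $c=1-y+Bx$, $\p=\p_x+B\p_y$ and
\begin{align*}
\log\Psi^\Pi&=\frac{28}3\log c+\sum_{2g-2+m>0}\hbar^{g-1}P^\Pi_{g,m}\,
\frac{x^m}{m!}\,c^{2-2g-m},\\
E^\Pi&=(A+2B)\,\p^2-2B_2\,\p\,\p_y-\bigl(B_3-(B-X)B_2+\tfrac25BX\bigr)\p_y^2\,.
\end{align*}
The {\it Feynman rule} \cite[Theorem~1]{CGL2}, in the zero gauge, states that
\begin{equation}\label{feynman}
\log\bigl(e^{\hbar E^\Pi/2}\,\Psi^\Pi\bigr)=\sum_{2g-2+m+n>0}\hbar^{g-1}f_{g,m,n}(X)\,
\frac{x^my^n}{m!\,n!}\,,
\end{equation}
where $f_{g,m,n}$ is a polynomial of degree at most $3g-3+m$. The left side is a sum over
stable graphs. The rule is proved for the Gromov-Witten frame, so it holds in every frame
with the same~$f_{g,m,n}$.

The {\it conifold frame} is $(\vp_0,\vp_1)$, where $\vp_0$ is a period which is
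holomorphic at $q_c$ and equal to $1$ there. We mark it by a superscript~$\circ$. The ratio
$t=\vp_1/\vp_0$ is a local coordinate at~$q_c$. In our normalization, the {\it gap theorem}
of~\cite{CGYZ} states that for $g\ge2$
\begin{equation}\label{gap}
R_g(t):=F^\circ_g-\frac{|b_{2g}|}{2g(2g-2)}\,\bigl(\sqrt5\,t\bigr)^{2-2g}
\quad\text{is holomorphic at }t=0,
\end{equation}
where $b_{2g}$ is the Bernoulli number. The choice of $\vp_0$ plays no role below.

For a constant quadratic operator $E$ and an affine function $l$, let $E(l)$ be the constant
vector field $\frac12[E,l]$. Then
\begin{equation}\label{commute}
e^{\hbar E/2}\,l=\bigl(l+\hbar E(l)\bigr)\,e^{\hbar E/2}.
\end{equation}
For a period $\sigma$ and a fixed $q$, put
$$l_\sigma=(1-y)\sigma+x\,D\sigma,\qquad
v_\sigma=D^2\sigma\,\p_x+\bigl(D^3\sigma+XD^2\sigma+\tfrac25XD\sigma\bigr)\p_y\,.$$

\begin{lmm}\label{prop_lmm}
If $\sigma$ lies in the span of $\Pi$, then $E^\Pi(l_\sigma)=v_\sigma$.
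\end{lmm}
\pf For $\sigma=\vp$ we have $l_\sigma=\vp c$ and $\p c=0$, and the claim is immediate.
For $\sigma=\vp^*-T_\Pi(q)\vp$ we have $l_\sigma=\vp Jx$, so
$E^\Pi(l_\sigma)=\vp J\bigl((A+2B)\p-B_2\p_y\bigr)$. At the point $q$,
$$D\sigma=\vp J,\qquad D^2\sigma=\vp J(A+2B),\qquad D^3\sigma=\vp J(3B_2+3AB+D^2J/J),$$
and the claim reduces to~\e{YYrel}.

\medskip
Now fix $q\in\cD_r$ and put
$$\hbar=\frac{I_0^2\la^2}{5Y},\qquad \Delta=E^\circ-E,\qquad
\alpha=\frac{2\pi\sqrt5}{I_0}\,l_{\vp_1}\,.$$
Thus $\alpha$ is an affine function of $z=(x,y)$, and $\alpha(0)=\A$. By~\e{feynman},
$\Psi=e^{\hbar\Delta/2}\Psi^\circ$. The next lemma is an instance of the principle that
the partition function transforms as a wave function~\cite{Wi,ABK}.

\begin{lmm}\label{shift_lmm}
For all $s$, we have
$Z_s=\bigl[e^{\hbar\Delta/2}\bigl(e^{-s\alpha/\la}\,\Psi^\circ\bigr)\bigr]_{z=0}\,$.
\end{lmm}
\pf We use the coordinates $c$ and $\tau=cT+I_1x$ of the Gromov-Witten frame. In them,
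$\p_c=-(T/I_1)\p-\p_y$. Let $H$ be the Taylor polynomial of degree $2$ of
$c^2F_0(\tau/c)$ at $(1,T)$. Then
\begin{equation}\label{PsiH}
\log\Psi=\frac{28}3\log c+\sum_{g\ge0}\Bigl(\frac\la c\Bigr)^{2g-2}F_g\Bigl(\frac\tau c\Bigr)
-\frac H{\la^2}-F_1(T),
\end{equation}
and $2\pi\alpha=\p_cH$ by~\e{vanishing}.

Let $\sigma=I_0\A$. Lemma~\ref{prop_lmm} for the conifold frame gives
$\Delta(l_\sigma)=v_\sigma-E(l_\sigma)$. By the same lemma for the Gromov-Witten frame, the
right side is unchanged if we add to $\sigma$ a combination of $I_0$ and~$I_0T$. In
computing it we may therefore take $\sigma=I_0\,u(T)$, where $u=u'=0$ at the given point and
$2\pi u''=-TF_0'''$. Then $l_\sigma=0$ and
$$v_\sigma=I_0I_1^2\,\Bigl(u''\,\p+\bigl(I_1u'''+(3A+2B+X)u''\bigr)\p_y\Bigr).$$
Since $F_0'''=5Y/(I_0^2I_1^3)$, we have $D\log F_0'''=-(3A+2B+X)$. This gives
$2\pi v_\sigma=(5Y/I_0)\,\p_c$, and hence
$$\alpha+\hbar\Delta(\alpha)=\frac1{2\pi}\bigl(\p_cH+\la^2\p_c\bigr)
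=\frac{\la^2}{2\pi}\;e^{-H/\la^2}\,\p_c\,e^{H/\la^2}.$$
By~\e{commute}, multiplying $\Psi^\circ$ by $e^{-s\alpha/\la}$ thus has the effect of
translating $e^{H/\la^2}\Psi$ by $c\mapsto c-s\la/2\pi$. Comparing~\e{PsiH} with~\e{Zs}
proves the lemma.

\subsection{Proof of Theorem~\ref{bound_thm}}

For $d=0$ the theorem follows from the formula of~\cite{FP},
$$|N_{g,0}|=\frac{100\,|b_{2g}b_{2g-2}|}{2g(2g-2)\,(2g-2)!}\,.$$
So let $d\ge1$. The letter $C$ denotes constants independent of $g$ and~$d$.

All stacks below on which we intersect are proper Deligne-Mumford stacks with projective
coarse spaces. For classes of the same dimension, we write $V\preceq V'$ if
$\gamma\cdot V\le\gamma\cdot V'$ for every product $\gamma$ of nef divisor classes. The
Chern classes of a nef vector bundle are $\succeq0$ on every subvariety~\cite{DPS}.

\begin{lmm}\label{pos_lmm}
Let $V$ be integral.\\
$($i$)$ Let $\xi$ be a nef divisor class and $\mathcal N$ a nef bundle. If $V'$ is a reduced
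union of irreducible components of codimension $j$ of the zero locus of a map
$\mathcal N(-\xi)\to\cO_V$, then $[V']\preceq\xi^j[V]$.\\
$($ii$)$ If $\mathcal N\to\mathcal N'$ is a generic isomorphism of nef bundles of rank $k$,
then $c_k(\mathcal N)[V]\preceq c_k(\mathcal N')[V]$.
\end{lmm}
\pf (i) Assume $j\ge1$, and blow up the zero scheme, with exceptional divisor~$\epsilon$.
The class $\xi-\epsilon$ is nef, since its line bundle is a quotient of~$\mathcal N$.
Therefore
$$\xi^j\succeq\xi^j-(\xi-\epsilon)^j=\epsilon\sum_{i=0}^{j-1}\xi^i(\xi-\epsilon)^{j-1-i}
\succeq\epsilon\,(\xi-\epsilon)^{j-1}.$$
Each component of $\epsilon$ contributes nonnegatively to the last class. Those which
dominate a component of $V'$ push forward to that component, counted with its Samuel
multiplicity.

(ii) We use MacPherson's graph construction. The graphs of the multiples of the map form a
family of sections of the Grassmann bundle of $\mathcal N\oplus\mathcal N'$. The universal
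quotient bundle is nef and restricts to $\mathcal N'$ on each graph. The limit cycle at
infinity is effective and contains the section $0\oplus\mathcal N'$, on which the universal
quotient is~$\mathcal N$.

\medskip\noindent
{\it The normal cone.} Let $M=\Mb_g(X_5,d)$, with universal curve~$\pi$ and universal
map~$f$, and let $L=f^*\cO(1)$. Let $W$ be the equation of~$X_5$. We choose very general
coordinates $x_0,\ldots,x_4$, once for all $g$ and~$d$. Then the generic stable map under
each component of the intrinsic normal cone of $M$ meets $x_0=0$ and $x_1=0$ transversally,
at distinct smooth points. Since the section of $X_5$ by $x_0=0$ is smooth, the map
$(\p_1W,\ldots,\p_4W):\cO(1)^{\oplus4}\to\cO(5)$ is onto on~$X_5$. Call its
kernel~$\mathcal K$. Fix $\nu\ge1$ such that $\mathcal K(\nu)$ and $T_{X_5}(\nu)$ are globally
generated, and fix a surjection $v:\cO(-\nu)^{\oplus N}\to T_{X_5}$.

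The sheaf $\mathcal E=(R^1\pi_*L^{-\nu})^{\oplus N}$ is a vector bundle of rank $k=Nm$, where
$m=g-1+\nu d$. It surjects onto the obstruction sheaf $R^1\pi_*f^*T_{X_5}$ relative to the
stack $\mathfrak M_g$ of prestable curves. By~\cite{BF}, it contains a cone $\sC$ of pure
dimension $k$ whose intersection with the zero section is the virtual class.

The dual $\mathcal E^\vee=\pi_*(\omega\otimes L^\nu)^{\oplus N}$ is nef. Indeed, for a family
over a smooth curve, mark the intersection points $\Si$ with a general hypersurface of
degree~$\nu$, after a base change. Then $\pi_*\omega(\Si)$, computed on the stable pointed
model, maps generically isomorphically to $\pi_*(\omega\otimes L^\nu)$. It is nef, being an
extension of a trivial bundle by the Hodge bundle.

Let $\overline\sC$ be the closure of $\sC$ in the bundle of lines in $\mathcal E\oplus\cO$, and let
$\eta$ be the hyperplane class, which is nef. Expanding in powers of $\eta$ gives
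\begin{equation}\label{first}
|N_{g,d}|=\Bigl|\int_{\overline\sC}c_k\bigl(\mathcal E(\eta)\bigr)\Bigr|
\le\int_{\overline\sC}c_k\bigl(\mathcal E^\vee(\eta)\bigr).
\end{equation}

\medskip\noindent
{\it Markings.} Put $m'=(\nu+5)d$ and $n=2d+m+m'$. Let $M'$ be the stack of stable maps in
$M$ together with four disjoint ordered sets of distinct smooth points, as follows. The sets
$\Si_0$ and $\Si_1$ are the divisors of $x_0$ and~$x_1$. The sets $\Si_2$ and $\Si_3$ have $m$
and $m'$ elements and satisfy
\begin{equation}\label{generic}
H^1\bigl(L^{-\nu}(\Si_2)\bigr)=0,\qquad H^0\bigl(L^5(\Si_2-\Si_3)\bigr)=0.
\end{equation}
Both line bundles have Euler characteristic~$0$. Such $\Si_2$ and $\Si_3$ exist for every map
transverse to the two hyperplanes: choose the points one at a time, each lowering $h^1$,
respectively~$h^0$. So $M'\to M$ is smooth, and its image contains the generic point under
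each component of~$\sC$. The domain is already stable when marked by $\Si_0+\Si_1$. Writing
$T_p$ for the tangent line at a marking~$p$, we obtain from~\e{generic} and the
trivialization of $L_p$ by $x_0$ an isomorphism
\begin{equation}\label{Eiso}
\bigoplus_{p\in\Si_2}T_p^{\oplus N}\cong\mathcal E\qquad\text{on }M'.
\end{equation}

\medskip\noindent
{\it A smooth thickening.} The following construction is in the spirit of the global
charts of~\cite{AMS}. Let $\ti M$ be the stack of stable $n$-pointed curves with sections
$h_1,\ldots,h_4$ of $\cO(\Si_0+\Si_2)$ such that
\begin{equation}\label{thick}
h_1|_{\Si_1}=0,\qquad W(1,h_1,\ldots,h_4)|_{\Si_3}=0.
\end{equation}
Let $e\in\bigoplus_{p\in\Si_2}T_p^{\oplus4}$ be the principal part of $h$ along~$\Si_2$. Setting
$h_i=x_i/x_0$ identifies $M'$ with an open substack of $\{e=0\}$. Indeed, near $M'$ a section
of $\cO(5\Si_0)$ which vanishes on $\Si_3$ is zero, by~\e{generic}.

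Along $M'$, the stack $\ti M$ is smooth over $\mathfrak M_g$, of constant dimension. To see
this, note that \e{generic} gives $H^1(L(\Si_2))=H^1(f^*\mathcal K(\Si_2))=0$. So the sections
$h$ form a vector bundle over the stack of pointed curves. The derivative of the second
equation in~\e{thick} is the surjection
$$H^0\bigl(L(\Si_2)\bigr)^{\oplus4}\to H^0\bigl(L^5(\Si_2)\bigr)\cong\C^{\Si_3},$$
and adding the simple zeros $\Si_1$ of $h_1$ is \'etale. We discard the components of $\ti M$ that
do not meet~$M'$.

On the first infinitesimal neighborhood of $M'$ in $\ti M$, the function $W(1,h)$ has at most
simple poles along~$\Si_2$. It therefore vanishes, again by~\e{generic}. So on this
neighborhood $h$ extends $f$ as a map to $X_5$ away from~$\Si_2$. Its principal part $e$ takes
values in $\ti{\mathcal E}=\bigoplus_{p\in\Si_2}T_p\otimes T_{f(p)}X_5$, and is a \v Cech representative
of the obstruction to extending~$f$ everywhere. The cokernel of
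$de:T_{\ti M/\mathfrak M_g}\to\ti{\mathcal E}$ is $R^1\pi_*f^*T_{X_5}$. Thus this two-term complex
represents the pull-back of the obstruction theory. If $\ti\sC\subset\ti{\mathcal E}$ is the normal
cone of $M'$ in $\ti M$, it follows that, under~\e{Eiso},
\begin{equation}\label{cones}
\sC\times_MM'=\bigl\{u:\ \bigl(v(f(p))\,u_p\bigr)_{p\in\Si_2}\in\ti\sC\bigr\}.
\end{equation}

\medskip\noindent
{\it The degree of the cone.} On $\Mb_{g,n}$, consider the bundle
$$\J=\biggl(\bigoplus_{p\in\Si_0+\Si_2}T_p\ \oplus\bigoplus_{p\in\Si_1+\Si_3}\cO\biggr)^{\oplus4}
\oplus\ \bigoplus_{p\in\Si_2}T_p^{\oplus N}.$$
The first summand records the principal parts and values of $h$, and the second carries the
variable~$u$. Let $\P$ be the bundle of lines in $\J\oplus\cO$, let $h_0$ be its last
coordinate, and let $\xi$ be its hyperplane class, which is nef. Let $\sZ$ be the closure in
$\P$ of the cycle $\{(u,e):e\in\ti\sC,\ e_p=v(f(p))u_p\}$. By~\e{cones}, this cycle is a copy of
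$\sC\times_MM'$. We claim that
\begin{equation}\label{degree}
\sZ\preceq(C\xi)^j\,[\P],\qquad j=\operatorname{codim}\sZ\le C(g+d).
\end{equation}

The stack $\ti M$, with $u$ arbitrary, is cut out in $\J$ by~\e{thick} and by the condition
that the data come from global sections. This condition is linear, with values in four copies
of $R^1\pi_*\cO(-\Si_1-\Si_3)$, whose dual $\pi_*\omega(\Si_1+\Si_3)$ is nef. So
Lemma~\ref{pos_lmm}(i) bounds the closure by a power of~$5\xi$.

Next let $\C^*$ act on $\P$ by scaling~$e$. The limit of this closure is an effective cycle in
the same class, and it contains the closure of $\ti\sC$, with $u$ arbitrary and with
multiplicities. On that closure, the data other than $e$ and $u$ come from sections of
$\cO(\Si_0)$, because this is a closed linear condition. We thus obtain sections
$h_0,\ldots,h_4$ of $\cO(\Si_0)\otimes\cO(\xi)$ on the universal stable curve.

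Finally, $v$ is given by fixed polynomials in the $x_i/x_0$. Hence the equations
$e_p=v(f(p))u_p$ homogenize to a section of $\bigoplus T_p^{\oplus4}\otimes\cO(C\xi)$. They cut out a
generically reduced locus on each component, since $v$ is onto. A second use of
Lemma~\ref{pos_lmm}(i) gives~\e{degree}.

\medskip\noindent
{\it Comparison.} Replace each component of $\sZ$ by the closure of the graph of its rational
maps to $\overline\sC$ and to $\Mb_{g,n}(X_5,d)$. The sections $x_i$ generate $L$ and are
generically proportional to the~$h_i$. So $x_i\mapsto h_i$ defines a homomorphism from $L$ to
the pull-back of $\cO(\Si_0)\otimes\cO(\xi)$. Pushing forward to the stable pointed curve and
evaluating at $\Si_2$, we get a map
$$\mathcal E^\vee\to\bigoplus_{p\in\Si_2}(T_p^\vee)^{\oplus N}\otimes\cO(\nu\xi),$$
which is a generic isomorphism by~\e{Eiso}. Its transpose applied to $u$, together with
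$h_0^{\nu+1}$, is a section of $(\mathcal E\oplus\cO)((\nu+1)\xi)$ which generically spans the
tautological line. This gives a nonzero map $\cO(\eta)\to\cO((\nu+1)\xi)$. With
$\psi_p=c_1(T_p^\vee)$, Lemma~\ref{pos_lmm}(ii) now yields
\begin{equation}\label{compare}
c_k\bigl(\mathcal E^\vee(\eta)\bigr)\,\sZ\preceq\prod_{p\in\Si_2}\bigl(\psi_p+(2\nu+1)\xi\bigr)^N\,\sZ.
\end{equation}

On the generic fiber of $\sZ\to\overline\sC$ over each component, the degree of
$\prod_{p\in\Si_2+\Si_3}\psi_p$ is at least $d!^2\,m!\,m'!$. Indeed, there are $d!^2$ orderings
of $\Si_0$ and~$\Si_1$. Take one distribution $(m_a),(m'_a)$ of $\Si_2,\Si_3$ among the components
of the domain which is allowed by~\e{generic}. It has $m!\,m'!/\prod m_a!\,m'_a!$ labelings.
By the dilaton equation, each contributes at least $\prod(m_a+m'_a)!$.

Combining this with \e{first}, \e{compare} and~\e{degree}, we obtain
$$d!^2\,m!\,m'!\;|N_{g,d}|\le\int_\P(C\xi)^j\prod_{p\in\Si_2}\bigl(\psi_p+(2\nu+1)\xi\bigr)^N
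\prod_{p\in\Si_2+\Si_3}\psi_p\,.$$
The powers of $\xi$ push forward to the homogeneous parts of $\prod_p(1-\psi_p)^{-n_p}$, where
$n_p\le N+4$. So the right side is at most $C^{g+d}$ times the sum of all integrals
$\int_{\Mb_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}$. There are at most $C^{g+n}$ nonzero ones. By
\cite[Proposition~1.2]{Ag}, each is at most
$$\Bigl(\frac32\Bigr)^{n-1}\frac{(6g+2n-5)!!}{24^g\,g!\,\prod(2k_i+1)!!}\le C^{g+n}\,(2g)!\,n!\,.$$
Since $n\le C(g+d)$ and $n!\le4^n\,d!^2\,m!\,m'!$, the theorem follows.

\subsection{The regular part at the conifold point}

We say that a series $\sum_{2g-2+m+n>0}V_{g,m,n}\hbar^{g-1}x^my^n$ has {\it type} $C$ if
$$|V_{g,m,n}|\le C^{2g-2+m+n}(2g)!\,.$$

\begin{lmm}\label{graph_lmm}
If $V$ has type $C$ and $E$ is a constant quadratic operator, then $\log(e^{\hbar E/2}e^V)$ has
type $C'$, where $C'$ depends only on $C$ and on a bound for the coefficients of~$E$.
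\end{lmm}
\pf The coefficient of $\hbar^{g-1}x^my^n/m!\,n!$ is a sum over connected stable graphs of genus
$g$ with $k=m+n$ labeled legs. Such a graph $\Gamma$ has at most $3g-3+k$ edges. If its vertices
have genera $g_a$ and valences~$k_a$, its contribution is at most
$$C_1^{g+k}\prod(2g_a)!\,k_a!\,\big/\,|\mathrm{Aut}\,\Gamma|.$$
The factor $\prod k_a!/|\mathrm{Aut}\,\Gamma|$ is at most the number of isomorphism classes of
orderings of the half-edges at the vertices.

An ordered graph with $h$ loops is determined by a plane spanning tree with its free half-edges,
the genera, the labels of the legs, and a pairing of $2h$ half-edges. So there are at most
$C_2^{g+k}\,k!\,h!$ of them. Since $h!\prod(2g_a)!\le(2g)!$ and $k!\le2^km!\,n!$, the lemma
follows.

\medskip
Theorem~\ref{bound_thm} and the convergence of $F_0$ and $F_1$ give
$|P_{g,m}|\le C^{2g-2+m}(2g)!\,m!$ on a small disc around $q=0$. So $\log\Psi$ has bounded type
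there. By Lemma~\ref{graph_lmm}, so does the series~\e{feynman}.

Its coefficients are polynomials in $X$ of degree at most $3g-3+m$. A polynomial of degree $j$
grows by a factor at most $C^j$ from a fixed disc to a fixed compact set. Hence \e{feynman} has
bounded type on every compact set of values of~$X$.

We now apply Lemma~\ref{graph_lmm} to $-E^\Pi$. It gives
\begin{equation}\label{allframes}
|F^\Pi_g|\le C^g\,(2g)!\qquad(g\ge2)
\end{equation}
on any compact set which avoids $0$ and $q_c$ and on which $\Pi$ is regular. Take the conifold
frame and a small circle $|t|=t_0$. By~\e{gap} and the maximum principle,
\begin{equation}\label{Rbound}
|R_g(t)|\le C^g\,(2g)!\qquad(|t|\le t_0,\ g\ge2).
\end{equation}

Let $q\in\cD_r$, with $r$ small. In the conifold frame put $c=l_{\vp_0}/\vp_0$. The term of genus
$g\ge2$ in $\log\Psi^\circ$ is
$$(\la I_0/\vp_0c)^{2g-2}\,F_g^\circ\bigl(l_{\vp_1}/l_{\vp_0}\bigr),$$
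where $F_g^\circ$ is viewed as a function of~$t$. Inserting~\e{gap}, we find
\begin{equation}\label{split}
\Psi^\circ=e^{\Phi(z)/\la^2}\,U,\qquad U=\exp\bigl(\sS(\la/\alpha(z))+\mathsf R(\la,z)\bigr).
\end{equation}
Here $\Phi=O(|z|^3)$ is holomorphic near $z=0$. The series $\mathsf R$ collects the genus one term
and the~$R_g$, and
$$\sS(u)=\sum_{g\ge2}\frac{|b_{2g}|}{2g(2g-2)}\,(2\pi u)^{2g-2}.$$
The ratio $I_0/\vp_0$ is bounded on~$\cD_r$. So \e{Rbound} provides a $\rho>0$, {\it independent
of}~$q$, such that $\wh{\mathsf R}$ is holomorphic on $|\ze|\le2\rho$ for all $z$ in a small ball.
The ball may depend on~$q$. We shrink $r$ so that $0<|\A|<\rho$.

\subsection{Proof of Theorem~\ref{res_thm}}

Products of series correspond to convolutions of Borel transforms. On a segment, an $n$-fold
convolution is $O(C^n/(n-1)!)$. Hence, if $\wh V$ continues along $[0,\ze_0]$, so do the Borel
transforms of $e^V$ and, when $v_0\ne0$, of $\log V$. The same estimate gives
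\begin{equation}\label{exp}
\cS_{\ze_0}(e^V)=\exp(\cS_{\ze_0}V)+O\bigl(e^{-\ze_0/\la}\bigr)
\end{equation}
as $\la\to0$ along a ray on which $\mathrm{Re}(\ze_0/\la)>0$.

We first treat the series~$U$. Euler's formula for $b_{2g}$ gives
$$\wh\sS(\ze)=\frac1{2\pi^2}\sum_{k\ge1}\frac1{k^3}\,\frac{3w-w^3}{(1-w^2)^2}\,\bigg|_{w=\ze/k}\,.$$
This function is meromorphic, with poles at the nonzero integers, and
\begin{equation}\label{residue}
-2\pi i\,\operatorname*{Res}_{\ze=k}\;e^{-u\ze}\,\wh\sS(\ze)
=\frac i{2\pi}\Bigl(\frac1{k^2}+\frac uk\Bigr)e^{-ku}\qquad(k\ge1).
\end{equation}
By~\cite{Sa}, the series whose Borel transforms continue along all paths avoiding $\Z$ are closed
under exponentiation. Thus the Borel transform of $\exp\sS(\la/\alpha)$ continues along all paths
avoiding~$\alpha\Z$. That of $e^{\mathsf R}$ is holomorphic on $|\ze|\le2\rho$. Their convolution can
therefore be continued along any path in $|\ze|\le\rho$ avoiding~$\A\Z$. So $\wh U$ continues along
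such a path, holomorphically for $z$ in a small ball.

Now let $\la$ be as in~(ii). Join the two rays by an arc of radius slightly less than~$\rho$ which
avoids the poles. Then \e{residue}, \e{exp} and~\e{pl} give
\begin{equation}\label{Ustokes}
\cS_+U=\sum_{0\le\ell<\rho/|\A|}p_\ell(\alpha/\la)\,e^{-\ell\alpha/\la}\,\cS_-U
+O\bigl(e^{-\rho'/|\la|}\bigr),
\end{equation}
uniformly for $z$ in a small ball.

It remains to pass to the Gromov-Witten frame. Since $\hbar\Delta/\la^2$ is a constant quadratic
operator, there is a linear map $a\mapsto w$ from $\R^2$ to $\C^2$ such that, for polynomials~$h$,
$$\bigl(e^{\hbar\Delta/2}h\bigr)(0)=\frac1{2\pi}\int_{\R^2}e^{-|a|^2/2}\,h(\la w)\,da.$$
Let $\omega(a)$ be a polynomial times the exponential of a linear form. Given a small ball
around $z=0$, choose $\kappa>0$ so that $|\la a|\le\kappa$ implies that $\la w$ is in the ball and
$|\Phi(\la w)/\la^2|\le|a|^2/4$. For a bounded holomorphic function $h$ on the ball, put
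$$\I_\la(h)=\frac1{2\pi}\int_{|\la a|\le\kappa/2}\omega(a)\,e^{-|a|^2/2}\,
e^{\Phi(\la w)/\la^2}\,h(\la w)\,da.$$
These functionals are bounded in the supremum norm, uniformly in~$\la$. Let $\Lambda_k(h)$ be the
integral over all of $\R^2$ of the coefficient of $\la^k$ in the same integrand. Let
$\G U=\sum_k\la^k\Lambda_k(U)$, where $\Lambda_k$ acts on each coefficient of~$U$. By
Lemma~\ref{shift_lmm} and~\e{split},
\begin{equation}\label{ZG}
e^{s\A/\la}Z_s=\G U\qquad\text{for }\ \omega=e^{-s(\alpha(w)-\A)}.
\end{equation}

\begin{lmm}\label{gauss_lmm}
The Borel transform of $\G U$ continues along every path along which $\wh U$ continues,
holomorphically for $z$ near~$0$. For a segment $[0,\ze_0]$, and $\la\to0$ on a ray with
$\mathrm{Re}(\ze_0/\la)>0$,
$$\cS_{\ze_0}(\G U)=\I_\la\bigl(\cS_{\ze_0}U\bigr)+O\bigl(e^{-\ze_0/\la}\bigr).$$
\end{lmm}
\pf By Cauchy's estimate on the circle $|\la|=\kappa/|a|$, the coefficient of $\la^k$ in
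$e^{\Phi(\la w)/\la^2}h(\la w)$ is at most $(|a|/\kappa)^ke^{|a|^2/4}\|h\|$. Therefore
\begin{equation}\label{Lambda}
|\Lambda_k(h)|\le C^{k+1}\sqrt{k!}\;\|h\|.
\end{equation}
Multiplication by $\la$ corresponds to integration in~$\ze$. So on a neighborhood of a fixed path,
$\wh{\la^kU}=O(C^k/k!)$. Hence $\sum_k\Lambda_k(\wh{\la^kU})$ converges uniformly there, which proves
the first claim.

Let $K=\lfloor1/|\la|\rfloor$ and $\cS=\cS_{\ze_0}$. The terms with $k>K$ contribute to $\cS(\G U)$ at
most $\sum_{k>K}C^k/\sqrt{k!}$, which is smaller than every $e^{-R/|\la|}$ as $\la\to0$. For $k\le K$,
integration by parts gives
$$\cS(\la^kU)-\la^k\cS U=-e^{-\ze_0/\la}\sum_{j=1}^k\la^{k+1-j}\,\wh{\la^jU}(\ze_0).$$
We apply~\e{Lambda} and use $\sqrt{k!}\le\sqrt{j!}\,K^{(k-j)/2}$. Since $|\la|\sqrt K\to0$, the resulting
double sum is bounded. Thus
$$\cS(\G U)=\sum_{k\le K}\la^k\Lambda_k(\cS U)+O\bigl(e^{-\ze_0/\la}\bigr).$$

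Finally we compare $\sum_{k\le K}\la^k\Lambda_k(h)$ with $\I_\la(h)$. Both the Taylor remainder on
$|\la a|\le\kappa/2$ and the Taylor polynomial outside this disc are at most
$$(K+2)\,(2|\la a|/\kappa)^{K+1}\,e^{|a|^2/4}\,\|h\|.$$
After integration this gives $O\bigl((C|\la|)^{K/2}\bigr)\|h\|$, which is again smaller than every
$e^{-R/|\la|}$. Taking $h=\cS U$ completes the proof.

\medskip
Lemma~\ref{gauss_lmm} and~\e{ZG} prove the first assertion of~(i). The second follows by taking the
logarithm along each segment from $0$ in the slit disc.

For~(ii), apply $\I_\la$ with $\omega=1$ to~\e{Ustokes}. By Lemma~\ref{gauss_lmm}, the left side becomes
$\cS_+Z$, up to the allowed error. At $z=\la w$ we have $\alpha(z)/\la=\A/\la+(\alpha(w)-\A)$. So the
$\ell$-th term on the right is $e^{-\ell\A/\la}$ times a polynomial in $1/\la$ whose coefficients are of
the form $\I_\la(\cS_-U)$, for various weights~$\omega$. Since
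$$p_\ell(\alpha/\la)\,e^{-\ell\alpha/\la}=p_\ell(-\p_s)\,e^{-s\alpha/\la}\big|_{s=\ell}\,,$$
Lemma~\ref{gauss_lmm} and~\e{ZG} identify it with the $\ell$-th term of~\e{stokes}. The powers of
$1/\la$ in the errors are absorbed by the strict inequality $\rho'<\rho\cos\theta$.

\subsection{Proof of Theorem~\ref{asym_thm}}

Let $F=\log Z$, and choose $\theta$ and $\rho'$ with $\rho'>|\A|$. We have $p_0=1$ and
$p_1(u)=\frac i{2\pi}(1+u)$, and a truncated Borel sum is asymptotic to its series. Hence
\e{stokes}, \e{exp} and~\e{phi} give
\begin{equation}\label{jump}
\cS_+F-\cS_-F=\frac i{2\pi}\,e^{-\A/\la}\biggl(\sum_{k<K}\phi_k\la^{k-1}+O(\la^{K-1})\biggr)
\end{equation}
as $\la\to0$ with $\A/\la>0$.

By Cauchy's formula,
$$F_g=\frac{(2g-3)!}{2\pi i}\oint\wh F(\ze)\,\ze^{2-2g}\,d\ze.$$
By Theorem~\ref{res_thm}(i), we can deform the contour into two arcs of $|\ze|=\rho$, the broken line
$\gamma$ from $\ze_-$ through $\A/2$ to~$\ze_+$, and its image under $\ze\mapsto-\ze$. The arcs contribute
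$O((2g-3)!\,\rho^{-2g})$, which is negligible because $\rho>|\A|$. The two broken lines contribute equally,
since $\wh F$ is odd.

On $\gamma$ we write
$$(2g-3)!\,\ze^{2-2g}=\int_0^{\infty\A}e^{-\ze/\la}\,\la^{1-2g}\,d\la.$$
Since $\int_\gamma e^{-\ze/\la}\wh F\,d\ze=\cS_+F-\cS_-F$, this gives
$$F_g=\frac1{\pi i}\int_0^{\infty\A}\bigl(\cS_+F-\cS_-F\bigr)\,\la^{1-2g}\,d\la
+O\bigl((2g-3)!\,\rho^{-2g}\bigr).$$
The difference $\cS_+F-\cS_-F$ is bounded on the ray, so the part of the integral away from $\la=0$ is
$O(C^g)$. Substituting~\e{jump} and using
$$\int_0^{\infty\A}e^{-\A/\la}\,\la^{k-2g}\,d\la=\Gamma(2g-1-k)\,\A^{k+1-2g},$$
we obtain the theorem.

\section{Further discussion of the large genus expansion}\label{further}

The paper~\cite{ZZ} closes with the suggestion that its hypergeometric series may have hidden modular
properties. Theorem~\ref{res_thm} exhibits such a property in a different variable. If we put
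$\tau=\la/2\pi$, then $Z_\ell$ is obtained from the full partition function by the substitution
$$(\tau,T)\longmapsto\Bigl(\frac\tau{1-\ell\tau}\,,\ \frac T{1-\ell\tau}\Bigr)$$
and multiplication by $(1-\ell\tau)^{1-\chi(X_5)/24}$. This is the action of
$\bigl(\begin{smallmatrix}1&0\\-\ell&1\end{smallmatrix}\bigr)\in SL_2(\Z)$ on the arguments of a Jacobi
form. The divergence of the genus expansion is thus governed by modular transforms of the expansion
itself, in a way reminiscent of quantum modular forms~\cite{Za}.

Our results fall short of the full conjecture of~\cite{GKKM} in two respects. We have not continued the
Borel transform beyond the disc of radius~$\rho$. We also have not located its singularities when $q$ is
far from~$q_c$, where \e{allframes} shows only that it has a positive radius of convergence. Near $q=0$
the nearest singularities should come from constant maps and rational curves, and the next ones should
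lie at distance of order~$|T|^2$. Theorem~\ref{bound_thm} is too weak to show this. The expected
distance suggests the following sharper bound, which we are unable to prove.

\medskip\noindent
{\it Conjecture:} The Gopakumar-Vafa invariants of $X_5$ satisfy
$|n_{g,d}|\le C^{g+d}\,(d^2/g)^{2g}$ for all $g\ge d\ge1$.

\end{document}
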